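\documentclass[a4paper,12pt,oneside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem*{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Pro}{Proposition}
\newtheorem*{Cor}{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}

\newcommand{\Cal}{\mathcal}
\newcommand{\fr}{\mathfrak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VN}{\mathit{VN}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\PSL}{\mathit{PSL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Multipliers and completely bounded multipliers]
{On multipliers and completely bounded multipliers -- a short proof for
$\SL(2,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\setcounter{equation}{2}

\begin{list}{}{\itemindent-5mm \labelwidth0pt \setlength{\leftmargin}{5mm}}
\item $L$ (or $L_G$) left regular representation of a locally compact group
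$G$\,, and $\VN(G)$ the von Neumann algebra that it generates.
\item $A(G)$ Fourier algebra, the predual of $\VN(G)$ under $(L(x),u)=u(x)$.
\item $M(A(G))$ the functions $f$ with $fA(G)\subseteq A(G)$; they are bounded
and continuous. The dual of $u\mapsto fu$ is a map $M_f$ on $\VN(G)$ with
$M_fL(\mu)=L(f\mu)$ for bounded measures $\mu$\,, and $\norm f_M=\norm{M_f}$.
\item $M_0(A(G))$ those $f$ for which $M_f$ is completely bounded, with
$\norm f_{M_0}=\norm{M_f}_{cb}$\,.
\item $C_0(G)$ continuous functions that tend to $0$ at infinity.
\item $\Cal B(\Cal H)$, $\Cal N(\Cal H)$ bounded and trace class operators on
a Hilbert space, paired by $\tr(ts)$. Inner products $(\;\mid\;)$ are linear
on the left.
\item $[p,q]$ the rank one operator $\zeta\mapsto(\zeta\mid q)\,p$\,.
\end{list}

\medskip\noindent
In $G=\PSL(2,\R)$ we consider the images of the matrices
\[
k_\varphi=\begin{pmatrix}\cos\varphi&-\sin\varphi\\
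\sin\varphi&\cos\varphi\end{pmatrix},\qquad
a_s=\begin{pmatrix}e^s&0\\0&e^{-s}\end{pmatrix},\qquad
n_b=\begin{pmatrix}1&0\\b&1\end{pmatrix}
\]
and the subgroups $K=\{k_\varphi\}$, $N=\{n_b\}$, $H=\{a_sn_b\}$. Then
$G=HK=K\{a_s:s\ge0\}K$\,. The characters of $K$ are
$\chi_m(k_\varphi)=e^{im\varphi}$ with $m\in2\Z$\,. We give $K$ measure $1$ and
use this basis to identify $L^2(K)$ with $l^2(2\Z)$, so the matrix units are
$e_{kl}=[\chi_k,\chi_l]$. For a bounded continuous $f$ on $G$ let
$f_{mn}=(\chi_n*f*\chi_m)\vert H$, that is,
\[
f_{mn}(h)=\int_K\int_K f(v^{-1}hu)\,\overline{\chi_m(u)}\,\chi_n(v)\,du\,dv\,.
\]
Let $\Cal A=\VN(H)\bar\otimes\Cal B(l^2(2\Z))$. An element $\sigma$ of the
predual $\Cal A_*$ is identified with its matrix of functions
$\sigma_{mn}(h)=(L_H(h)\otimes e_{nm}\,,\sigma)$. These conventions agree with
those of Losert \cite{L}, to whom the following result is due.

\begin{Thm}
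Let $G=\PSL(2,\R)$.

\noindent{\rm(a)} $M(A(G))=M_0(A(G))$, and $\norm f_M=\norm f_{M_0}$ for every
multiplier $f$\,.

\noindent{\rm(b)} For $f\in C_0(G)$ these two conditions are equivalent:
\begin{enumerate}
\item $f\in M(A(G))$;
\item the matrix $(f_{mn})_{m,n\in2\Z}$ belongs to $\Cal A_*$\,, and there is a
bounded linear map $\theta_f\colon\Cal N(l^2(2\Z))\to\Cal A_*$ with
$\theta_f(e_{kl})=(f_{m-k\;n-l})_{m,n\in2\Z}$\,.
\end{enumerate}
When they hold, $\norm f_M=\norm f_{M_0}=\norm{\theta_f}$.

\noindent{\rm(c)} Every $f\in M(A(G))$ has a limit $\lambda$ at infinity. Thus
$f-\lambda\in M(A(G))\cap C_0(G)$, and moreover
$\norm f_M=\norm{f-\lambda}_M+\lvert\lambda\rvert$\,.
\end{Thm}

The proof below also covers $\SL(2,\R)$ and the other finite coverings of
$\PSL(2,\R)$; this is explained at the end. For (a) it gives more: the
statement holds for every Lie group with non-abelian Lie algebra
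(Proposition~\ref{auto}), and hence for every connected Lie group.

For $K$-bi-invariant functions, (a) goes back to Cowling and Haagerup
\cite{CH}. The argument for general $f$ in \cite{L} is the only earlier one
that I know. It passes through the unitary dual of $G$\,, asymptotics of
Clebsch--Gordan coefficients, two ultraproducts and an approximation by
Whittaker functions. It also uses Smith's theorems on module maps \cite{S} and
Veech's theorem on weakly almost periodic functions \cite{Ve}. None of these
is needed here. We construct approximate matrix units in $\VN(G)$ on which
$M_f$ acts as a Schur multiplier, and this proves (a) directly. Parts (b) and
(c) then follow by averaging over $H$. Apart from textbook facts, the only
result quoted is Proposition~\ref{HS}.

Several ingredients are borrowed. De Canni\`ere and Haagerup
\cite[Th.\,1.6]{DH} showed that $f\in M_0(A(G))$ if and only if $f\otimes1$ is
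a multiplier on $G\times SU(2)$; there the extra factor supplies the matrix
units. The operators $T_\eps(\phi)$ used below are the usual quantization of
functions on the dual of a Lie algebra, and Lemma~\ref{scale} is an elementary
form of its classical limit (Rieffel \cite{R}; see also \cite{NV}). Testing a
multiplier on operators supported near the identity is familiar from theorems
of de Leeuw type \cite{CPPR}. The use of the amenable subgroup $H$ comes from
\cite{CH}, and an averaging similar to Lemma~\ref{equi} occurs in \cite{St}.
The proof of (c) adapts the argument of Howe and Moore \cite{HM}.

\medskip\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}
We turn to the {\sc proof} of the Theorem. The starting point is the standard
description of $M_0(A(G))$, due to Bo\.zejko and Fendler \cite{BF}; see
Jolissaint \cite{J} for this form.

\begin{Pro}\label{HS}
For a continuous function $f$ on a locally compact group $G$ and $c\ge0$\,,
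the following are equivalent.
\begin{itemize}
\item[(i)] $f\in M_0(A(G))$ and $\norm f_{M_0}\le c$\,.
\item[(ii)] For all $r\ge1$, all $x_1,\dots,x_r\in G$ and all complex
$r\times r$ matrices $\gamma$\,,
\[
\bigl\lVert\bigl(f(x_i^{-1}x_j)\,\gamma_{ij}\bigr)_{i,j}\bigr\rVert
\le c\,\norm\gamma\qquad\text{(operator norms).}
\]
\item[(iii)] There are continuous maps $P,Q$ from $G$ to a Hilbert space with
$\norm{P(x)}^2\le c$\,, $\norm{Q(y)}^2\le c$ and
$f(y^{-1}x)=(P(x)\mid Q(y))$ for all $x,y\in G$\,.
\end{itemize}
\end{Pro}

Since $f$ is continuous, it is enough to check (ii) on a dense subset of
$G^r$. The easy implication (iii)$\Rightarrow$(ii) does not use continuity of
$P,Q$\,, so any factorization of a continuous $f$ gives
$\norm f_{M_0}\le\sup\norm{P(x)}\,\sup\norm{Q(y)}$.

Next we restate condition (2) in terms of the dual map of $\theta_f$\,. It
holds if and only if there is a w*-continuous linear map
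$\Theta\colon\Cal A\to\Cal B(L^2(K))$ such that
\begin{equation}\label{ker}
\bigl(\Theta(L_H(h)\otimes[q',p'])\,p\bigm| q\bigr)=
\int_K\int_K f(v^{-1}hu)\;p(u)\overline{p'(u)}\;q'(v)\overline{q(v)}\,du\,dv
\end{equation}
for all $h\in H$ and $p,p',q,q'\in L^2(K)$, and then
$\norm{\theta_f}=\norm\Theta$. Indeed, let $\theta$ be the predual map of
$\Theta$\,. For $(p,q,p',q')=(\chi_k,\chi_l,\chi_m,\chi_n)$, formula
\eqref{ker} reads $\theta(e_{kl})_{mn}(h)=f_{m-k\;n-l}(h)$. Both sides of
\eqref{ker} are bounded and linear or conjugate linear in each of the four
functions, so this case implies the general one. The first requirement in (2)
is the case $k=l=0$\,.

\begin{proof}[Proof of $(2)\Rightarrow(1)$]
Let $x_i=h_iu_i$ with $h_i\in H$, $u_i\in K$ ($1\le i\le r$). By density we
may assume that the $u_i$ are distinct. Let $I\subseteq K$ be an arc around the
identity, so short that the arcs $u_iI$ are disjoint, and let $p_i$ be the
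indicator function of $u_iI$, normalized in $L^2(K)$. Put
\[
t=\sum_{i,j}\gamma_{ij}\,L_H(h_i^{-1}h_j)\otimes[p_i,p_j]\in\Cal A\,.
\]
Conjugation by the diagonal unitary with entries $L_H(h_i)$ shows that
$\norm t=\norm\gamma$. By \eqref{ker} and the disjointness of the arcs,
\[
(\Theta(t)\,p_j\mid p_i)=\gamma_{ij}\int_K\int_K
f(v^{-1}h_i^{-1}h_ju)\,p_j(u)^2\,p_i(v)^2\,du\,dv\,.
\]
These numbers form a matrix of norm at most $\norm{\theta_f}\,\norm\gamma$. As
$I$ shrinks, they converge to $\gamma_{ij}f(x_i^{-1}x_j)$. By
Proposition~\ref{HS}, $f\in M_0(A(G))$ and
$\norm f_{M_0}\le\norm{\theta_f}$.
\end{proof}

The main step is (a). It rests on a {\bf rescaling} near the identity, under
which a Lie group becomes commutative while the adjoint action is unchanged.
For this step, $G$ is any Lie group, $d$ its dimension and $\fr g$ its Lie
algebra, equipped with a Lebesgue measure. For $\phi\in L^1(\fr g)$,
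$\omega\in\fr g^*$ and $\eps>0$ put
\[
\hat\phi(\omega)=\int_{\fr g}\phi(X)\,e^{-i\omega(X)}\,dX\,,\qquad
T_\eps(\phi)=\int_{\fr g}\phi(X)\,L(\exp\eps X)\,dX\in\VN(G)\,.
\]
Clearly $\norm{T_\eps(\phi)}\le\norm\phi_1$\,.

\begin{Lem}\label{scale}
For $\phi,\psi\in L^1(\fr g)$, with $\phi*\psi$ their convolution on the
vector space $\fr g$\,,
\[
\limsup_{\eps\to0}\,\norm{T_\eps(\phi)\,T_\eps(\psi)}\le\norm{\phi*\psi}_1\,,
\qquad
\liminf_{\eps\to0}\,\norm{T_\eps(\phi)}\ge\norm{\hat\phi}_\infty\,.
\]
\end{Lem}

\begin{proof}
By approximation in $L^1$ we may take $\phi,\psi$ continuous with compact
support. In exponential coordinates near the identity, left Haar measure is
$J(X)\,dX$ with $J$ continuous, and we normalize it by $J(0)=1$. For small
$\eps$\,, the operator $T_\eps(\psi)$ is left convolution by the function
$\psi_\eps$ on $G$ given by
\[
\psi_\eps(\exp\eps X)=\eps^{-d}\,\psi(X)/J(\eps X)
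\]
for $X$ in the support of $\psi$\,, and by $0$ elsewhere. The differential of
the group law at the identity is addition. Hence
\[
Y_\eps(X,Z)=\eps^{-1}\log\bigl(\exp(-\eps X)\exp(\eps Z)\bigr)
\longrightarrow Z-X
\]
uniformly on bounded sets, and there is a ball $B\subseteq\fr g$ such that
$\phi_\eps*\psi_\eps$ is supported in $\exp(\eps B)$ for all small $\eps$\,.
From $(\phi_\eps*\psi_\eps)(x)=\int\phi(X)\,\psi_\eps(\exp(-\eps X)\,x)\,dX$
we get $\phi_\eps*\psi_\eps=(\rho^\eps)_\eps$\,, where $\rho^\eps$ vanishes
outside $B$ and
\[
\rho^\eps(Z)=\int_{\fr g}\phi(X)\,\psi(Y_\eps(X,Z))\,
\frac{J(\eps Z)}{J(\eps Y_\eps(X,Z))}\,dX\qquad(Z\in B).
\]
Thus $\rho^\eps\to\phi*\psi$ uniformly. It follows that
\[
\norm{T_\eps(\phi)T_\eps(\psi)}\le\norm{\rho^\eps}_1\to\norm{\phi*\psi}_1\,,
\qquad
\norm{T_\eps(\phi)}\ge\frac{\norm{(\rho^\eps)_\eps}_2}{\norm{\psi_\eps}_2}
\to\frac{\norm{\phi*\psi}_2}{\norm\psi_2}\,.
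\]
The supremum of the last quotient over $\psi\ne0$ is $\norm{\hat\phi}_\infty$\,.
\end{proof}

This provides the approximate {\bf matrix units}.

\begin{Pro}\label{auto}
Let $G$ be a Lie group whose Lie algebra is not abelian. Then every
$f\in M(A(G))$ belongs to $M_0(A(G))$, and $\norm f_{M_0}=\norm f_M$\,.
\end{Pro}

\begin{proof}
We verify Proposition~\ref{HS}(ii) with $c=\norm f_M$\,. The kernel of $\Ad$
is a closed subgroup that is not open, so it is nowhere dense. We may therefore
assume that $\Ad x_1,\dots,\Ad x_r$ are distinct.

Choose $\omega\in\fr g^*$ such that the functionals $\omega\circ\Ad x_i$ are
distinct; this excludes only finitely many proper subspaces. Choose a
neighbourhood $U$ of $\omega$ such that the sets $U\circ\Ad x_i$ are disjoint.
Take a Schwartz function $\phi$ with $\hat\phi$ real, supported in $U$, and
$\hat\phi(\omega)=1$. Then $T=T_\eps(\phi)$ is self-adjoint and bounded
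uniformly in $\eps$\,, and $\liminf\norm T\ge1$ by Lemma~\ref{scale}. Below,
$o(1)$ refers to norm convergence as $\eps\to0$\,.

We have $L(x_i)^{-1}TL(x_i)=T_\eps(\phi_i)$, where $\phi_i\,dX$ is the image
of $\phi\,dX$ under $\Ad x_i^{-1}$. The support of $\hat\phi_i$ lies in
$U\circ\Ad x_i$\,. So for $i\ne j$ we have $\phi_i*\phi_j=0$\,, and
Lemma~\ref{scale} gives
\[
\norm{TL(x_ix_j^{-1})T}=\norm{T_\eps(\phi_i)\,T_\eps(\phi_j)}=o(1)\,.
\]
Let $R\colon L^2(G)^r\to L^2(G)$ be the row with entries $L(x_i)^{-1}T$. We
have just shown that $R^*R=1\otimes T^2+o(1)$. The square root is uniformly
continuous on bounded sets of positive operators, so
$\lvert R\rvert=1\otimes\lvert T\rvert+o(1)$. For an $r\times r$ matrix
$\gamma$ put
\[
S(\gamma)=R\,(\gamma\otimes1)\,R^*
=\sum_{i,j}\gamma_{ij}\,L(x_i)^{-1}T^2L(x_j)\in\VN(G)\,.
\]
The polar decomposition of $R$ yields
\begin{equation}\label{norm}
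\norm{S(\gamma)}
=\bigl\lVert\,\lvert R\rvert\,(\gamma\otimes1)\,\lvert R\rvert\,\bigr\rVert
=\norm\gamma\,\norm T^2+o(1)\,.
\end{equation}
On the other hand,
\[
L(x_i)^{-1}T^2L(x_j)=\int_{\fr g}\int_{\fr g}\phi(X)\,\phi(Y)\,
L\bigl(x_i^{-1}\exp(\eps X)\exp(\eps Y)\,x_j\bigr)\,dX\,dY\,.
\]
Applying $M_f$ inserts the factor $f(x_i^{-1}\exp(\eps X)\exp(\eps Y)\,x_j)$,
which is bounded and tends pointwise to $f(x_i^{-1}x_j)$. By dominated
convergence,
\[
M_f\,S(\gamma)=S(\gamma')+o(1)\,,\qquad\text{where}\quad
\gamma'_{ij}=f(x_i^{-1}x_j)\,\gamma_{ij}\,.
\]
Now \eqref{norm}, applied to $\gamma$ and to $\gamma'$, gives
$\norm{\gamma'}\,\norm T^2\le\norm f_M\,\norm\gamma\,\norm T^2+o(1)$. Hence
$\norm{\gamma'}\le\norm f_M\,\norm\gamma$, and so
$\norm f_{M_0}\le\norm f_M$\,. The reverse inequality is trivial.
\end{proof}

\begin{Cor}
Statement {\rm(a)} holds for every connected Lie group.
\end{Cor}

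Indeed, the groups not covered by Proposition~\ref{auto} are abelian, and a
bounded map into a commutative C*-algebra is completely bounded with the same
norm.

\medskip
We return to $G=\PSL(2,\R)$. Both remaining assertions come from a
factorization that is {\bf equivariant} for $H$.

\begin{Lem}\label{equi}
Let $f\in M_0(A(G))$ and $c=\norm f_{M_0}$\,. There are a continuous unitary
representation $\pi$ of $H$ on a separable Hilbert space $\Cal H$ and weakly
continuous maps $P,Q\colon G\to\Cal H$\,, each with total range, such that
$\norm{P(x)}^2\le c$\,, $\norm{Q(y)}^2\le c$ and
\[
f(y^{-1}x)=(P(x)\mid Q(y))\,,\quad P(hx)=\pi(h)P(x)\,,\quad
Q(hy)=\pi(h)Q(y)
\]
for all $x,y\in G$ and $h\in H$.
\end{Lem}

\begin{proof}
Take $P',Q'\colon G\to\Cal H'$ from Proposition~\ref{HS}(iii). Since $H$ is
solvable, $l^\infty(H)$ has a right invariant mean. For bounded functions
$\xi,\eta\colon H\to\Cal H'$, let $(\xi\mid\eta)$ be the mean of
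$h\mapsto(\xi(h)\mid\eta(h))$. Dividing out null vectors and completing gives a
Hilbert space on which right translation is a unitary representation $\pi$ of
$H$. The classes $P(x)$ of $h\mapsto P'(hx)$ and $Q(y)$ of $h\mapsto Q'(hy)$
satisfy the stated bounds and identities.

Project $P$ onto the closed span of $Q(G)$. Let $\Cal H$ be the closed span of
the new $P(G)$, and project $Q$ onto $\Cal H$\,. Both subspaces are
$\pi$-invariant, so the bounds and identities persist, and both ranges are now
total in $\Cal H$\,. Consequently the continuity of $f$ makes $P$ and $Q$
weakly continuous, and so $\Cal H$ is separable. Finally, $\pi$ is continuous
because
\begin{equation}\label{coef}
(\pi(h)P(x)\mid Q(y))=f(y^{-1}hx)\,.\qedhere
\end{equation}
\end{proof}

We first apply this to the behaviour at {\bf infinity}.

\begin{proof}[Proof of {\rm(c)}]
By (a), we may use Lemma~\ref{equi} and work with the $M_0$-norm. The maps
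$P',Q'$ of Proposition~\ref{HS}(iii) show that $f$ is uniformly continuous on
both sides:
\[
\lvert f(zg)-f(z)\rvert\le\sqrt c\,\norm{P'(g)-P'(e)}\,,\qquad
\lvert f(g^{-1}z)-f(z)\rvert\le\sqrt c\,\norm{Q'(g)-Q'(e)}\,.
\]
Let $\Cal H_0$ be the closed subspace of all $\zeta\in\Cal H$ with
$\pi(a_s)\zeta\to0$ weakly as $s\to+\infty$\,. Testing against the vectors
$\pi(a_{s'})\zeta$ shows that this condition is equivalent to
$(\pi(a_s)\zeta\mid\zeta)\to0$\,. Replacing $s$ by $-s$ only conjugates this
number, so $s\to-\infty$ defines the same subspace.

Let $n$ be an upper or lower triangular unipotent element. Then
$a_sna_{-s}\to e$ for one of the two directions $s\to\pm\infty$\,. In that
direction, by uniform continuity,
\[
\bigl(\pi(a_s)(P(nx)-P(x))\bigm|Q(y)\bigr)
=f\bigl(y^{-1}(a_sna_{-s})\,a_sx\bigr)-f(y^{-1}a_sx)\longrightarrow0\,.
\]
Since $Q(G)$ is total, $P(nx)-P(x)\in\Cal H_0$\,. Such elements $n$ generate
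$G$\,, so $P$ is constant modulo $\Cal H_0$\,. The same holds for $Q$\,, because
passing to $\overline{f(x^{-1})}$ interchanges $P$ and $Q$\,. Write
\[
P(x)=P_0(x)+\xi\,,\quad Q(y)=Q_0(y)+\eta\,,\qquad
P_0(x),Q_0(y)\in\Cal H_0\,,\quad\xi,\eta\perp\Cal H_0\,,
\]
and put $\lambda=(\xi\mid\eta)$. Then
$f(y^{-1}x)-\lambda=(P_0(x)\mid Q_0(y))$. The projection onto $\Cal H_0$
commutes with $\pi(a_s)$, and therefore
\[
f(y^{-1}a_sx)-\lambda=(\pi(a_s)P_0(x)\mid Q_0(y))\longrightarrow0
\qquad(s\to+\infty).
\]
These functions of $(x,y)$ are equicontinuous, so the convergence is uniform
on $K\times K$. As $G=K\{a_s:s\ge0\}K$, we obtain $f-\lambda\in C_0(G)$.
Moreover, by the Cauchy--Schwarz inequality in $\R^2$,
\[
\norm{f-\lambda}_{M_0}+\lvert\lambda\rvert\le
\sqrt{c-\norm\xi^2}\,\sqrt{c-\norm\eta^2}+\norm\xi\,\norm\eta\le c
=\norm f_{M_0}\,.
\]
The opposite inequality is the triangle inequality.
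\end{proof}

For the last implication we need a classical property of the
{\bf $ax+b$\,-group} $H$ (Gelfand and Naimark \cite{GN}). We include the short
proof.

\begin{Lem}\label{normal}
Let $\pi$ be a continuous unitary representation of $H$ on a separable Hilbert
space, without non-zero $N$-fixed vectors. Then $L_H(h)\mapsto\pi(h)$ extends
to a normal representation of $\VN(H)$.
\end{Lem}

\begin{proof}
By Stone's theorem, $\pi(n_b)=e^{ibD}$ with $D$ self-adjoint and injective, and
$\pi(a_s)D\,\pi(a_{-s})=e^{-2s}D$\,. The spectral subspaces for $D>0$ and $D<0$
are thus $H$-invariant. On each of them we have the Weyl relations
\[
\pi(a_s)\,\lvert D\rvert^{i\tau}\,\pi(a_{-s})
=e^{-2is\tau}\,\lvert D\rvert^{i\tau}\qquad(s,\tau\in\R).
\]
By the Stone--von Neumann theorem, every pair of continuous one-parameter
unitary groups with these relations is a multiple of one fixed irreducible
pair. Hence $\pi$ is a direct sum of copies of two fixed representations
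$\pi_+,\pi_-$\,, one for each sign of $D$\,. This applies in particular to
$L_H$\,, whose restriction to $N$ is a multiple of the regular representation
of $N\cong\R$\,. So both $\pi_+$ and $\pi_-$ occur in $L_H$\,, and $\pi$ is
contained in a multiple of $L_H$\,.
\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
Let $f\in M(A(G))\cap C_0(G)$. By (a), Lemma~\ref{equi} applies with
$c=\norm f_M$\,. By \eqref{coef} and totality, all coefficients of $\pi$ vanish
at infinity, so $\pi$ has no non-zero $N$-fixed vector. By Lemma~\ref{normal},
$\pi\otimes\id$ is a normal representation of $\Cal A$ on
$\Cal H\otimes L^2(K)=L^2(K,\Cal H)$. Define
$V,W\colon L^2(K)\to L^2(K,\Cal H)$ by
\[
(Vp)(u)=p(u)\,P(u)\,,\qquad(Wq)(v)=q(v)\,Q(v)\,.
\]
These functions are measurable, since $P,Q$ are weakly continuous and $\Cal H$
is separable. Both operators have norm at most $\sqrt c$\,. Hence
\[
\Theta(t)=W^*\,(\pi\otimes\id)(t)\,V
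\]
is w*-continuous with $\norm\Theta\le c$\,. For $t=L_H(h)\otimes[q',p']$ we get
\[
(\Theta(t)\,p\mid q)=\int_K\int_K(\pi(h)P(u)\mid Q(v))\;
p(u)\overline{p'(u)}\;q'(v)\overline{q(v)}\,du\,dv\,,
\]
which is \eqref{ker}, by \eqref{coef}. So (2) holds and
$\norm{\theta_f}\le\norm f_M$\,. Together with
$\norm f_M\le\norm f_{M_0}\le\norm{\theta_f}$, obtained earlier, this
completes the proof of the Theorem.
\end{proof}

Finally, consider the {\bf coverings}. Let $G$ be connected and locally
isomorphic to $\SL(2,\R)$, with finite centre $C$\,. Let $K$ be the preimage of
the rotation group, which is a circle containing $C$\,, and lift the
one-parameter subgroups $a_s$\,, $n_b$ and the upper unipotent one to $G$\,.
The decompositions of $G$ used above remain valid, and the two unipotent
subgroups still generate $G$\,. So the Theorem and its proof hold unchanged,
with $\widehat K$ in place of $2\Z$\,.

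In the version stated in \cite{L} for $\SL(2,\R)$, the map $\theta_f$ is
defined only on those $e_{kl}$ for which $\chi_k,\chi_l$ are trivial on $C$\,.
This amounts to requiring \eqref{ker} only for $C$-invariant $p,q$\,. The
implication $(1)\Rightarrow(2)$, with its bound, follows by restriction. For
$(2)\Rightarrow(1)$, take the $u_i$ distinct modulo $C$\,, let $p_{i,z}$ be the
normalized indicator function of $zu_iI$ for $z\in C$\,, and use
\[
t=\sum_{z\in C}\sum_{i,j}\gamma_{ij}\,L_H(h_i^{-1}h_j)\otimes
[p_{i,z},p_{j,z}]\,,\qquad
p_i=\lvert C\rvert^{-1/2}\sum_{z\in C}p_{i,z}\,.
\]
For short arcs $I$ we again have $\norm t=\norm\gamma$, and the $p_i$ are
orthonormal and $C$-invariant. Since $C$ is central,
$(\Theta(t)\,p_j\mid p_i)\to\gamma_{ij}f(x_i^{-1}x_j)$ as before. Thus this
version holds as well, with the same equality of norms.

\end{document}
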